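\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{exam}[theo]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\Op}{\mathrm{Op}}

\begin{document}

\title{\sc Strichartz estimates for almost every asymptotically hyperbolic metric with partially hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for almost every metric in a conformal class of asymptotically hyperbolic metrics, one dominating unstable bundle along the trapped set suffices for the non endpoint Strichartz estimates to hold with no loss. The dimension is arbitrary. Nothing is assumed on the pressure, on the size of the trapped set, or on the dynamics in the other directions.
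\end{abstract}

\section{The results}

Consider the Schr\"odinger group $e^{it\Delta_G}$ of a complete connected Riemannian manifold $(\M,G)$ of dimension $n\ge2$. A pair $(p,q)$ is admissible when
\[
\frac2p+\frac nq=\frac n2,\qquad p\ge2,\qquad (p,q)\ne(2,\infty),
\]
and the corresponding Strichartz estimate holds with loss $s\ge 0$ if
\begin{equation}\label{str}
\|e^{it\Delta_G}u_0\|_{L^p([0,1];L^q(\M))}\lesssim\|u_0\|_{H^s(\M)} .
\end{equation}

We first recall what is known. One can take $s=0$ on $\R^n$, and $s=1/p$ on closed manifolds \cite{BGT}. On asymptotically hyperbolic (AH) manifolds, Bouclet \cite{Bo} proved that no loss occurs outside a large compact set, whatever the trapping. He asked whether trapping AH manifolds can satisfy (\ref{str}) with $s<1/p$. Burq, Guillarmou and Hassell \cite{BGH} obtained $s=0$ for uniformly hyperbolic trapped sets in negative curvature, under the pressure condition of \cite{NZ1}, which says that the trapped set is thin. On negatively curved surfaces the pressure condition was removed by Huang, Sogge, Tao and Zhang \cite{HSTZ}, using the spectral gaps of \cite{BD,Va,Ta}; see also \cite{JW,WW}. For normally hyperbolic trapping, where the trapped set is a smooth symplectic submanifold, the necessary $L^2$ estimates are in \cite{WZ,NZ2,Dy}. In dimension $n\ge3$, thick trapped sets are not covered by these works, even in negative curvature.

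All these results need exponential instability in every direction transverse to the trapped set. Our purpose is to show that, if one discards a negligible set of metrics, it is enough to have instability in one dominating direction.

We use the class of manifolds of \cite{Bo}. Thus $(\M,G_0)$ is AH if, outside a compact set, it is isometric to $(R_0,\infty)_r\times S$ with metric $dr^2+e^{2r}g(r)$. Here $S$ is closed, and $\partial_r^k(g(r)-g)=O(r^{-\tau-k})$ in $C^\infty(S)$ for all $k$, for some metric $g$ and some $\tau>0$. We fix $R$ such that the level sets of $r$ are strictly convex for $r\ge R$, and we let $\cO$ be the relatively compact open set $\{r<R\}$.

Let $G$ be equal to $G_0$ outside $\cO$, and let $\Phi^t$ be its geodesic flow. The trapped set $K\subset S^*\M$ is the union of the bounded orbits. It is compact and lies over $\cO$.

\begin{defi}
The trapping is partially hyperbolic if there is a continuous invariant splitting $T_\rho S^*\M=E^u_\rho\oplus E^{cs}_\rho$, $\rho\in K$, such that $E^u_\rho\neq0$, $E^{cs}_\rho$ contains the generator of the flow, and, for some $C,c>0$,
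\[
|d\Phi^t w|\le Ce^{-ct}|d\Phi^tv|,\qquad t\ge0,
\]
for all unit vectors $v\in E^u_\rho$ and $w\in E^{cs}_\rho$.
\end{defi}

This condition is open for the $C^2$ topology on metrics. It includes hyperbolic and normally hyperbolic trapping. It also allows conjugate points, elliptic directions, homoclinic tangencies and trapped sets with interior.

We next say what ``almost every metric'' means. Fix a finite atlas near $\overline\cO$ and a function $0\le\vartheta\in C_0^\infty(\R^n)$ equal to $1$ near $0$. Set $\vartheta_\beta(y)=y^\beta\vartheta(y)$. Let $Z_j$ be a maximal $4^{-j}$-separated subset of $\{z\in\cO : \mathrm{dist}(z,\partial\cO)\ge2^{-j/2}\}$, for a fixed auxiliary metric. With $j_0$ large, put
\begin{equation}\label{random}
G_\omega=\frac{G_0}{1+V_\omega},\qquad
V_\omega(x)=\sum_{j\ge j_0}2^{-j^2}\sum_{z\in Z_j}\sum_{|\beta|\le2}\omega_{j,z,\beta}\,\vartheta_\beta\big(2^j(x-z)\big).
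\end{equation}
Each term is written in a chart containing a ball of fixed radius about $z$. The $\omega_{j,z,\beta}$ are independent, with a common smooth density supported in $[-1,1]$. The functions $V_\omega$ are supported in $\overline\cO$ and form a compact subset of $C^\infty$, which shrinks to $0$ as $j_0\to\infty$.

\begin{theo}\label{main}
Let $(\M,G_0)$ be any AH manifold. For almost every $\omega$, if the trapping of $G=G_\omega$ is partially hyperbolic, then the following statements hold.

(i) The trapped set has measure zero.

(ii) For all $\chi\in C_0^\infty(\M)$, $\varphi\in C_0^\infty(0,\infty)$ and $N$, there is $C$ such that, for small $h>0$,
\[
\|\chi e^{it\Delta_G}\varphi(-h^2\Delta_G)\chi\|_{L^2\to L^2}\le Ch^N,\qquad Ch\log(1/h)\le|t|\le1 .
\]

(iii) For every admissible pair with $p>2$,
\[
\|e^{it\Delta_G}u_0\|_{L^p([0,1];L^q(\M))}\lesssim\|u_0\|_{L^2(\M)} .
\]
If $p=2$ and $n\ge3$, then (\ref{str}) holds for every $s>0$.
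\end{theo}

The law of $V_\omega$ does not change if $G_0$ is modified in $\cO$. Hence the statement holds for a prevalent set of conformal factors in the sense of \cite{HSY}, and in particular for a $C^\infty$ dense set. By the $TT^*$ argument, (ii) gives the local smoothing effect with a logarithmic loss.

Negative curvature makes the trapped set hyperbolic, so the theorem has the following consequence, with no pressure condition.

\begin{coro}
Let $G_0$ be AH, of any dimension, with negative sectional curvature on $\overline\cO$. If $j_0$ is large, then (ii) and (iii) hold for almost every $G_\omega$.
\end{coro}

The theorem also applies to stable trapping, and it is false with ``every'' in place of ``almost every''.

\begin{exam}\rm
Let $(N,g_N)$ be closed and negatively curved, and let $G_0=dy^2+w(y)^2g_N$ on $\R\times N$. Assume that $w=e^{|y|}$ for large $|y|$, that the critical points of $w$ are a nondegenerate local maximum at $0$ and two minima, and that $w$ is $C^2$ close to $1$ between the minima.

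The trapped geodesics stay between the minima and have $\dot y$ small. There the flow is $C^1$ close to that of the product metric, so the trapping is partially hyperbolic. The trapped set has nonempty interior. Separation of variables gives quasimodes of infinite order, with frequency $\lambda$, concentrated in $|y|\lesssim\lambda^{-1/2}$. So for $G_0$ the estimate (\ref{str}) requires $s\ge\frac12(\frac12-\frac1q)$. By Theorem \ref{main}, almost every small perturbation (\ref{random}) removes this loss entirely for $p>2$.
\end{exam}

Some instability is needed, because a nonresonant totally elliptic closed geodesic forces a loss and persists under perturbation. For $C^1$ generic symplectic diffeomorphisms, the absence of totally elliptic periodic orbits implies partial hyperbolicity \cite{SX}. This suggests that our hypothesis is close to the weakest possible, but we do not prove such a converse. We also leave open whether $s=0$ is allowed when $p=2$.

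\medskip

Let us describe the proof informally. At frequency $1/h$ we use a single level $j$ of (\ref{random}), whose bumps have width and amplitude $h^{o(1)}$. Such a bump is tiny for the geometry, but it moves a geodesic by much more than a wavelength. We exploit this three times.

First, we apply it to the probability that a geodesic survives for a long time. Its oscillations along $E^{cs}$ are carried by exponentially many orbits, which meet different bumps, and so they cancel. As a result the indicator function of $K$ is H\"older continuous, hence zero almost everywhere.

Second, two quantum paths which do not meet the same bumps are orthogonal on average. We may therefore add probabilities instead of amplitudes, which is why no pressure condition appears.

Third, whenever a path meets bumps that it has not met before, the wave is spread along $E^u$ and loses all but a power of $h$ of its mass. Few paths avoid doing so repeatedly, and each of those decays by the uncertainty principle.

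Several of the tools come from earlier work. Small random perturbations, depending on $h$, were used to study long time quantum evolution in negative curvature in \cite{ER,IV}. Prevalence arguments for partially hyperbolic maps go back to Tsujii \cite{Ts}, and Section \ref{size} uses the Fourier decomposition of Baladi and Tsujii \cite{BT}. Statement (i) is an analogue for open systems of generic ergodicity. See \cite{Er1} for a use of independent perturbations at many scales in that problem, and the introduction of \cite{Er2} for recent announcements on the Pugh--Shub conjecture; we use none of these results. The expansion in paths follows \cite{NZ1}, and the idea of combining local decay with Strichartz estimates on logarithmic times is from \cite{BGH}.

\medskip

Section \ref{strategy} reduces the theorem to three propositions. Section \ref{flow} collects the facts on the geodesic flow. The three propositions are proved in Sections \ref{size}, \ref{decay} and \ref{logtime}. The appendix contains an inverse Strichartz inequality.

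\section{The strategy of the proof of Theorem \ref{main}}\label{strategy}

\subsection{The setup}\label{setup}

We identify $S^*\M$ with the bundle of half lines in $T^*\M$, which does not depend on the metric. Its dimension is $d=2n-1$, and $-\rho$ denotes the reverse of $\rho$. After changing the unit of length, the injectivity radius over $\overline\cO$ exceeds $100$.

We let $P=-h^2\Delta_G/2$ and $U(t)=e^{-itP/h}$, and we also write $\Phi^t$ for the Hamiltonian flow of $|\xi|_G^2/2$. Transported unitarily to the fixed space $L^2(dG_0)$, the operator is
\begin{equation}\label{formP}
P=-\tfrac{h^2}2\,\mathrm{div}_{G_0}\big((1+V_\omega)\nabla_{G_0}\big)+h^2q_\omega ,
\end{equation}
where $q_\omega$ is a bounded function, rational in the $2$-jet of $V_\omega$.

By separability, it suffices to prove each almost sure statement for the metrics in a small $C^\infty$ neighborhood $\V$ of a metric $G_*$ which satisfies its hypotheses. We fix a small neighborhood $\U$ of the trapped set of $G_*$. If $\V$ is small, the trapped sets of all $G\in\V$ lie in a compact subset of $\U$.

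Given $h$, we set
\[
L=\log\frac1h,\quad j=\lfloor L^{1/3}\rfloor,\quad \ell=2^{-j},\quad a=2^{-j^2},\quad \delta=\ell/L,\quad \ell'=L^4\ell .
\]
Thus $a$ and $\ell$ are $h^{o(1)}$, $a=O(\ell^\infty)$, and $e^{CL^{1/6}}=\ell^{-o(1)}$. The points of $Z_j$ are called \emph{sites}.

We freeze all the variables in (\ref{random}) except those of level $j$, and probabilities refer to the latter. The \emph{reference metric} is obtained by setting them to $0$. We assume that all the metrics obtained by varying them belong to $\V$; if $G_\omega\in\V$, this is true for small $h$. By the Borel--Cantelli lemma, an estimate which fails with probability $O(h^2)$ holds almost surely for all large integers $1/h$.

\subsection{Semiclassical tools}

We use compactly supported symbols in the classes $S_\nu$, $\nu<1/2$, in which each derivative costs $h^{-\nu}$. Egorov's theorem holds modulo $O(h^\infty)$ for $|t|\le\theta L$, with symbols in $S_{\nu+C\theta}$, provided that $\nu+C\theta<1/2$ and the orbits stay in a compact set (see for instance \cite{DG}). Throughout, $\theta$ denotes a small constant.

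We need the following form of the uncertainty principle. It is related to the commutator argument of \cite{Dy}.

\begin{lemm}\label{unc}
Let $0\le t\le\theta L$, and suppose that the orbit of $\rho_0$ stays in a fixed compact set during $[0,t]$. Let $\|v\|\le1$, with $v$ microlocalized in the ball of radius $h^{1/2-\theta}$ about $\rho_0$. Let $X$ and $Y$ be real affine functions in canonical coordinates near $\rho_0$ and $\Phi^t(\rho_0)$, with quantizations $\hat X$ and $\hat Y$. Put $\sigma=h|\{X,Y\circ\Phi^t\}(\rho_0)|$. Then
\[
\|(\hat Y+i)^{-1}U(t)v\|^2\lesssim\sigma^{-1}\|\hat Xv\|+h^{1/4}.
\]
\end{lemm}

\begin{proof}
Replace $P$ by its quadratic Taylor polynomial along the orbit, as in \cite{CR}. By Duhamel's formula, this changes $U(t)v$ by $O(h^{-1}(h^{1/2-\theta}e^{Ct})^3)=O(h^{1/4})$. The new propagator conjugates $\hat Y$ to the quantization $\hat Y_1$ of an affine function, and $[\hat X,\hat Y_1]=\pm i\sigma$. Up to a unitary equivalence, $\hat Y_1=y_1$ and $\hat X=\pm\sigma D_{y_1}$. Then $\sup_{y_1}\|v(y_1,\cdot)\|^2\le2\sigma^{-1}\|\hat Xv\|$, and we integrate against $(1+y_1^2)^{-1}$.
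\end{proof}

\subsection{The main steps of the proof}

Let $\chi\in C_0^\infty(\M)$, and let $\varphi(P)$ be a smooth spectral cutoff to $1/2<|\xi|<2$. General cutoffs reduce to these by a partition of unity and a change of $h$.

\begin{prop}\label{pthin}
Almost surely, if the trapping is partially hyperbolic, then $K$ has measure zero. It also has measure zero in the local strong unstable manifold of each of its points.
\end{prop}

\noindent{\it Proof.} See Section \ref{size}.

\begin{prop}\label{pdecay}
Almost surely, if the trapping is partially hyperbolic, then for all $N$ and $T$ there is $C$ such that
\[
\|\chi U(t)\varphi(P)\chi\|\le Ch^N,\qquad CL\le|t|\le T/h .
\]
\end{prop}

\noindent{\it Proof.} See Section \ref{decay}, which uses Proposition \ref{pthin}.

\begin{prop}\label{plog}
Let $G$ be any AH metric with partially hyperbolic trapping, and let $(p,q)$ be admissible with $p>2$. There is $c>0$ such that
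\[
\|\chi U(t)\varphi(P)u\|_{L^p([0,cL];L^q)}\lesssim h^{-1/p}\|u\|_{L^2}.
\]
\end{prop}

\noindent{\it Proof.} See Section \ref{logtime}.

\medskip

\noindent{\bf Proof of Theorem \ref{main}.} Statements (i) and (ii) are Propositions \ref{pthin} and \ref{pdecay}. For (iii) we use two results of \cite{Bo}, valid on every AH manifold. By \cite[Theorem 1.2]{Bo}, there is $\chi$ such that $(1-\chi)e^{it\Delta_G}$ satisfies the estimates without loss. By the Littlewood--Paley inequality of \cite[Section 2.3]{Bo}, it suffices to treat frequency localized data. After rescaling time, it remains to prove
\[
\|\chi U(t)\varphi(P)u\|_{L^p([0,2/h];L^q)}\lesssim h^{-1/p}\|u\|_{L^2}.
\]
Cut $[0,2/h]$ into intervals of length $cL$, and split the associated $TT^*$ operator into blocks. Each block is $O(h^{-2/p})$ from $L^{p'}L^{q'}$ to $L^pL^q$, by Proposition \ref{plog}. Outside a bounded number of diagonals the blocks are $O(h^2)$, by Proposition \ref{pdecay} and Sobolev embedding. Since $p'\le p$, the sum is $O(h^{-2/p})$.

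If $p=2$, we use the estimates of \cite{BGT} on unit intervals instead. There are then $O(L)$ diagonals, and the loss is $L^{1/2}$. \qed

\section{Estimates on the geodesic flow near the trapped set}\label{flow}

\subsection{Cones}\label{cones}

Extend $E^u$ and $E^{cs}$ continuously to $\U$, and call a thin cone about $E^u$ the unstable cone. If $\U$ and $\V$ are small, then along long orbit segments in $\U$ this cone is mapped strictly inside itself. Its vectors grow exponentially, and exponentially faster than those which remain outside it \cite{HPS}. The same holds in $T^*\M$ once the radial direction is added to $E^{cs}$. By symplectic duality, the backward flow has a dominated splitting whose slower part is the symplectic orthogonal of $E^u$.

A change of time makes the rates uniform.

\begin{lemm}\label{timechange}
There are a smooth function $0<b\le1$ and constants $0<\kappa_-<\kappa_+$ with the following property. On the trapped set of $G_*$, the iterates $F^t$ of $F(\rho)=\Phi^{b(\rho)}(\rho)$ expand $E^{cs}$ by at most $Ce^{\kappa_-t}$, and they expand the quotient by $E^{cs}$ by at least $C^{-1}e^{\kappa_+t}$.
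\end{lemm}

\begin{proof}
For $T$ large, the functions $f_-=T^{-1}\log\|d\Phi^T|_{E^{cs}}\|$ and $f_+=-T^{-1}\log\|(d\Phi^T|_{E^u})^{-1}\|$ satisfy $0\le f_-<f_+$. Choose $c>0$ and a smooth $\beta>0$ with $f_-\le(1-c)\beta$ and $(1+c)\beta\le f_+$. By subadditivity, the two expansions under $d\Phi^t$ are respectively $\lesssim\exp\int_0^tf_-\circ\Phi^s ds$ and $\gtrsim\exp\int_0^tf_+\circ\Phi^sds$.

Divide the generator of the flow by $\beta$. The cocycle modulo the flow direction is only reparametrized, and the component along the flow is bounded by a time integral of that cocycle. The new flow thus has rates $1-c$ and $1+c$. Let $F$ be one of its small time maps.
\end{proof}

For $G\in\V$ we define $F$ by the same formula, with the same $b$. After an arbitrarily small change of $\kappa_\pm$, it has an unstable cone on $\U$ with these rates.

\subsection{Sites and paths}

Fix $C_0$ such that the bumps attached to a site $z$ are supported in $B(z,C_0\ell/2)$. A curve \emph{touches} $z$ if its projection to $\M$ meets $B(z,C_0\ell)$. It \emph{hits} $z$ if its projection passes within $O(\delta)$ of $z$. Each point of a curve in $\U$ hits some site.

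\begin{lemm}\label{kick}
(i) Suppose that the reference geodesic from $\rho$ hits $z$ at a time in $[t/3,2t/3]$, where $t\approx1$. Then $(\omega_{j,z,\beta})_\beta\mapsto\Phi^t(\rho)\in S^*\M$ is a submersion. Its differential has a right inverse of norm $O((a\ell)^{-1})$.

(ii) Suppose that it hits $z$ and $z'$ at times which differ by an amount in $[\frac13,1]$. Then every unit normal Jacobi field is, up to $o(1)$ and after the two passages, equal to $a^{-1}$ times the variation of the geodesic in a fixed bounded direction of the variables of $z$ and $z'$.
\end{lemm}

\begin{proof}
Dilate by $1/\ell$ about $z$. The metric becomes flat up to $o(1)$, and the geodesic becomes a line $y=sv$ up to $o(1)$. To first order, a perturbation $a\psi$ changes the travel time, the outgoing direction and the outgoing position by nonzero multiples of
\[
a\int\psi\,ds,\qquad a\int\partial_\nu\psi\,ds,\qquad a\int s\,\partial_\nu\psi\,ds\qquad(\nu\perp v).
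\]
The first integral is positive for $\psi=\vartheta$. It vanishes for $\psi=\vartheta\langle y,\nu\rangle$ and $\psi=\vartheta\langle y,\nu\rangle\langle y,v\rangle$. For these two functions, the other integrals form the Gram matrix of $1$ and $s$ for the weight $\vartheta(sv)$, which is invertible. Undoing the dilation multiplies positions by $\ell$, and (i) follows.

For (ii), the same computation shows that each site produces, up to $o(a)$, $a$ times any normal Jacobi field vanishing at that site. The two sites are not conjugate, so these fields span.
\end{proof}

A \emph{path} is a piecewise geodesic $x(\cdot)$ of the reference metric, seen in $S^*\M$. It has duration $O(L)$, speed constant up to $O(L\delta)$ and lying in $[1/3,3]$, and jumps of size $O(\delta)$ at uniformly separated times. We prolong it by two units of time at both ends. A point is \emph{near} a path if it is within $\ell'$ of $\pm x(s')$ for some $s'$. We fix a large constant $T_0$, and say that the time $s$ is \emph{recurrent} if $x(s)$ is within $\ell'$ of $\pm x(s')$ for some $s'\le s-T_0$.

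\begin{lemm}\label{private}
(i) Suppose that $x(s)$ is not near the path $x'$. For all $u\in[s,s+1]$ outside a set of measure $o(1)$, the sites hit by $x(u)$ are not touched by $x'$.

(ii) Suppose that $s\ge4T_0$ is not recurrent. For all $u\in[s,s+1]$ outside a set of measure $o(1)$, the sites hit by $x(u)$ are touched by $x|_{[0,s+T_0]}$ only at times $u+O(\ell)$.
\end{lemm}

\begin{proof}
(i) The points $x(u)$ stay at distance $\gtrsim\ell'$ from $\pm x'$. So wherever the projections come within $O(\ell)$, they make an angle $\gtrsim\ell'$. Each unit arc of $x'$ thus excludes a set of times of measure $O(\ell/\ell')$, and there are $O(L)$ arcs.

(ii) It is enough to show that $x(u)$ is not within $c\ell'$ of $\pm x(u')$ when $u'\le s+T_0$ and $|u-u'|\ge1$. Suppose that it is. If $u'\le s-T_0-1$, then $s$ is recurrent. Otherwise $|u-u'|\le T_0+2$. The sign $-$ is impossible, since $x((u+u')/2)$ would be close to its own reverse. With the sign $+$, the path is nearly periodic on $[s-3T_0,s]$. A multiple of the period then shows that $s$ is recurrent, if $c$ is small.
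\end{proof}

\subsection{Unstable discs}

Let $f_s$ be a composition of $s$ maps, all $C^2$ close to $F$, or all $C^2$ close to $\Phi^1\times\mathrm{Id}$ on $S^*\M\times\R^k$. Let $D$ be a flat disc of dimension $\dim E^u$. Assume that, along orbits which stay near the trapped set, $f_s(D)$ is tangent to the unstable cone for $s\ge s_0$.

The graph transform gives the following standard facts for $s\ge Cs_0$ \cite{HPS,Do}. If $x$ stays in $\U$ up to time $s$, the intrinsic ball of small fixed radius $4\delta_0$ about $f_s(x)$ in $f_s(D)$ has bounded curvature. Its successive preimages shrink exponentially, and the Jacobian of $f_s|_D$ varies by a bounded factor on its preimage in $D$. Let $B_s(x)\subset D$ be the preimage of the ball of radius $\delta_0$.

\begin{lemm}\label{disc}
Let $Cs_0\le s_1<\dots<s_I$. Let $E$ be a set of points in the middle half of $D$ which stay in $\U$ up to time $s_I$, and suppose that the $B_{s_1}(x)$ are much smaller than $D$. Assume that, for all $x\in E$ and $i<I$, the $Ce^{-c(s_{i+1}-s_i)}$-neighborhood of $f_{s_i}(E)$ fills a proportion at most $\eta$ of the intrinsic ball of radius $3\delta_0$ about $f_{s_i}(x)$. Then $|E|\le(C\eta)^{I-1}|D|$.
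\end{lemm}

\begin{proof}
Let $E_i=\bigcup_{x\in E}B_{s_i}(x)$. Choose a maximal $\delta_0$-separated subset of $f_{s_i}(E)$. The balls of radius $\delta_0/2$ about its points are disjoint and lie in $f_{s_i}(E_i)$. The balls of radius $3\delta_0$ cover $f_{s_i}(E_{i+1})$, which is contained in the neighborhood of the statement. Bounded distortion gives $|E_{i+1}|\le C\eta|E_i|$.
\end{proof}

Our first application says that frequent recurrence is unlikely. Put $t_0=\lceil L/\kappa_+\rceil$.

\begin{lemm}\label{rare}
Let $f_s$ be $F^s$ with a bounded number of translations of size $o(\delta)$ inserted. Let $\rho$ be uniformly distributed in a ball of radius $h^{1-\theta}$, and let $\Gamma$ be a union of $O(L)$ unit geodesic arcs. Let $t-t_0\approx L$ and $\varsigma>0$. Call $s$ a return if $f_s(\rho)$ is within $O(\ell')$ of $\pm\Gamma$, or of $\pm$ an arc of bounded length through some $f_{s'}(\rho)$ with $s'\le s-T_0/2$.

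The probability that $\rho$ stays in $\U$ up to time $t$ and has at least $\varsigma(t-t_0)$ returns in $[t_0,t]$ is at most $e^{-c\varsigma(t-t_0)}$ for small $h$. The constant $c$ depends only on $\V$.
\end{lemm}

\begin{proof}
Foliate the double of the ball by parallel discs tangent to the unstable cone. For $s\ge t_0$, the sets $B_s(x)$ have diameter $O(h)$. We can select $I\approx\varsigma(t-t_0)/\log(1/\ell)$ returns which are $C\log(1/\ell)$ apart. Fix these returns, and fix for each of them the sign and either the arc of $\Gamma$ or the index $s'$. There are $L^{CI}$ choices. Let $E$ be the set of points corresponding to one choice.

Consider two points of $f_{s_i}(E)$ in the same intrinsic ball, at distance $\Delta$. Their target arcs are equal, or at distance at most $Ce^{-cT_0}\Delta$. The ball is transverse to the flow, so $\Delta\lesssim\ell'+e^{-cT_0}\Delta$, whence $\Delta\lesssim\ell'$. Lemma \ref{disc} applies with $\eta=C\ell'$. The probability is therefore $\lesssim L^{CI}(C\ell')^{I-1}$.
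\end{proof}

\section{The size of the trapped set}\label{size}

In this section $\chi\in C_0^\infty(\U;[0,1])$ equals $1$ near the trapped sets of all the metrics in $\V$. We set
\[
\cL f=\chi\cdot f\circ F,\qquad \sigma_t=\cL^t\chi .
\]
Cover $\overline\U$ by small charts, in each of which $E^{cs}$ is within $\epsilon/10$ of a fixed subspace $E_0$. Here $\epsilon$ is small. Take a partition of unity $\psi$ subordinate to the charts, and cutoffs $\tilde\psi$ equal to $1$ on $\mathrm{supp}\,\psi$. For dyadic $\mu$, let $\Pi_\mu$ and $\Pi'_\mu$ be operators $\tilde\psi\,m(D/\mu)\psi$, where $m$ is supported in $|\xi|\approx1$ and, respectively, in
\[
\{|\xi_{|E_0}|\ge\epsilon|\xi|\}\qquad\text{and}\qquad\{|\xi_{|E_0}|\le2\epsilon|\xi|\}.
\]
Let $Q$ be a similar cutoff to $|\xi|\lesssim h^{-\theta}$. We choose these operators so that $Q+\sum_{\mu>h^{-\theta}}(\Pi_\mu+\Pi'_\mu)$, summed over the charts, is the identity on functions supported in $\U$. The chart is omitted from the notation.

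\begin{prop}\label{holder}
There is $c>0$ such that, almost surely for $G_\omega\in\V$, $\sup_t\|\Pi_\mu\sigma_t\|_\infty\lesssim\mu^{-c}$.
\end{prop}

Let $\tau=\lfloor\theta'L\rfloor$ with $\theta'\ll\theta$, and let $\mu,\mu'\ge h^{-\theta}$. Since $\cL^s$ has norm $O_k(e^{Cks})$ on $C^k$,
\begin{equation}\label{smooth}
\|\Pi_\mu\cL^s\|_{C^k\to L^\infty}\lesssim_kh^{k\theta/2},\qquad s\le\tau .
\end{equation}
Moreover, as operators on $L^\infty$,
\begin{equation}\label{nonstat}
\Pi_\mu\cL^\tau\Pi'_{\mu'}=O((\mu+\mu')^{-\infty}),\qquad
\Pi_\mu\cL^\tau\Pi_{\mu'}=O(h^\infty)\ \text{ if }\ \mu'\le c\mu e^{-\kappa_-\tau}.
\end{equation}
The second estimate also holds for $Q$, with $\mu'=h^{-\theta}$. Both follow by nonstationary phase, since the derivatives of the phase and amplitude only cost powers of $e^{C\tau}$. Indeed, the transpose of $dF^\tau$ expands the cone of $\Pi'$ and maps it well outside the cone of $\Pi$. Also, if it maps $\eta$ to a covector $\xi$ close to the cone of $\Pi$, then $|\xi|\lesssim e^{\kappa_-\tau}|\eta|$.

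We shall meet the products
\[
W=\Pi_{1/h}\cL^\tau\Pi_{\mu_1}\cL^\tau\cdots\Pi_{\mu_{i-1}}\cL^\tau Z,\qquad h^{-\theta}\le\mu_1,\dots,\mu_i\le h^{-2},
\]
where $i$ is bounded and $Z$ is $Q$ or $\Pi_{\mu_i}$. We put $\mu_Z=h^{-\theta}$ or $h^{-2}$ accordingly, and $t=i\tau$.

\begin{lemm}\label{cancel}
There is $c_1>0$, independent of $\theta$, $\theta'$ and $i$, with the following property. If $t-t_0\gtrsim L$, then with probability $1-O(h^\infty)$,
\[
\|W\|_{L^\infty\to L^\infty}\lesssim h^{-d\theta}\mu_Z^de^{-c_1(t-t_0)} .
\]
\end{lemm}

\begin{proof}
The kernel of $W$ has derivatives of polynomial size in $1/h$. By a union bound over a grid, it suffices to estimate it at one point $(\rho,\rho')$.

\emph{Expansion in words.} Each $\Pi$ is an integral of translations against a kernel with bounded $L^1$ norm. Up to $O(h^\infty)$, we restrict the translations to sizes at most $h^{\theta/2}$, and at most $h^{1-\theta}$ for the first one. Write $\chi=\sum\chi_\alpha$, with bumps $\chi_\alpha\ge0$ of size $\delta$, and insert this in each factor $\cL$. We get $W(\rho,\rho')=\sum_wX_w$, a sum over words $w=(w_0,\dots,w_{t-1})$. Only $h^{-C}$ words contribute. Each of them defines a path, made of the reference arcs of length $b$ issued from the centers of its bumps.

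Consider the random orbit $(\rho_s)$ obtained by drawing the first translation uniformly in the ball of radius $h^{1-\theta}$, and the others according to the moduli of their kernels. For every $\omega$,
\begin{equation}\label{dominate}
|X_w|\le H\cdot\Big(\text{mean of }\prod_s\chi_{w_s}(\rho_s)\Big),\qquad H=Ch^{-d\theta}\mu_Z^d .
\end{equation}
Lemma \ref{rare} applies to this orbit once the later translations are fixed.

\emph{Removal of recurrent words.} Call a step $s\in[t_0,t)$ \emph{isolated} if its initial time is not recurrent and its initial point is not near the part of the path which starts $T_0$ later. Call $w$ \emph{free} if at least half of these steps are isolated.

An orbit following a word which is not free has at least $\varsigma(t-t_0)$ returns, for a fixed $\varsigma>0$. Indeed, if $s$ is close to a later step $s''$, then $s''$ is a return. Among the steps close to the same $s''$, all but a bounded number are returns, because they are close to the earliest one. By Lemma \ref{rare} and (\ref{dominate}), these words contribute at most $He^{-c(t-t_0)}$.

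\emph{Moments.} Let $X$ be the sum over the free words, and expand $\E|X|^{2k}$ over $2k$-tuples of words. Suppose that one word $w$ of a tuple has an isolated step $s$ whose initial point is near none of the other $2k-1$ paths. By Lemma \ref{private}, there is a site $z$ which is hit in the middle third of this step, and which is touched by no other step of any of the $2k$ words. So only one factor $f\mapsto\chi_{w_s}\,f\circ F$ in the whole product depends on the variables of $z$.

By Lemma \ref{kick}(i) and integration by parts in these variables, the average of this factor maps $L^\infty$ to $C^{k'}$ with norm $h^{-o(1)}$, for every $k'$. There is an operator $\Pi$ at most $\tau$ steps to its left, and the cutoffs $\chi_\alpha$ only add $h^{-o(1)}$ to (\ref{smooth}). Hence the tuple contributes $O(h^\infty)$.

In the remaining tuples, each path has half of its steps in $[t_0,t)$ near other paths. For a uniformly random subset $J$ of $\{1,\dots,2k\}$, such a step belongs to a path in $J$ and is near a path outside $J$ with probability at least $1/4$. So for some $J$, at least $k/8$ paths in $J$ have a proportion at least $1/16$ of their steps near paths outside $J$. We use (\ref{dominate}) with $2k$ independent orbits, condition on those outside $J$, and apply Lemma \ref{rare} to the others. This gives
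\[
\E|X|^{2k}\le C_kH^{2k}e^{-ck(t-t_0)}+O(h^\infty),
\]
with $c$ independent of $k$. Markov's inequality with $k$ large concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holder}]
Fix $T$ and let $\varpi(\mu)=\max_{s\le T}\|\Pi_\mu\sigma_s\|_\infty$, the maximum being also over the charts. Let $1/h$ be dyadic. Write $\Pi_{1/h}\sigma_s=\Pi_{1/h}\cL^\tau\sigma_{s-\tau}$ and decompose $\sigma_{s-\tau}$. Repeat this on the terms $\Pi_\mu\sigma_{s-\tau}$ with $\mu\le h^{-2}$, for $N$ rounds in all. The terms with $\Pi'$ are negligible by (\ref{nonstat}). Those in which the remaining time drops below $\tau$ are negligible by (\ref{smooth}). We obtain
\[
\varpi(1/h)\le(CL)^N\Big(\sum_{\mu>h^{-2}}\varpi(\mu)+\max\|W\|+h\Big),
\]
where either $Z=Q$ and $i\le N$, or $Z=\Pi_{\mu_N}$ and $i=N$.

If $Z=Q$, then by (\ref{nonstat}) $W$ is negligible unless $t\ge(1-\theta)L/\kappa_--C$. Since $\kappa_-<\kappa_+$, this gives $t-t_0\ge c_0L$, with $c_0$ independent of the small number $\theta$. Choose $\theta$ with $4d\theta\le c_0c_1$, and then $N$ with $c_1(N\tau-t_0)\ge(3d+1)L$. By Lemma \ref{cancel}, almost surely $\max\|W\|\le h^{2c}$ for all small dyadic $h$, with some $c\in(0,1/2)$.

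The number $\Theta=\sup_\mu\mu^c\varpi(\mu)$ is finite, because the $\sigma_s$ are smooth. For $h$ below a threshold independent of $T$, we have shown that $h^{-c}\varpi(1/h)\le\Theta/2+1$. Hence $\Theta$ is bounded independently of $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pthin}]
The functions $\sigma_t$ decrease to a limit which is $1$ on $K$ and $0$ on the orbits escaping in the future. By Poincar\'e recurrence, this limit is $\mathbf 1_K$ almost everywhere. Proposition \ref{holder} then says that $\mathbf 1_K$ is microlocally in the H\"older--Zygmund class $C^c$ outside an $O(\epsilon)$-cone about the annihilator of $E^{cs}$.

The set $K$ is invariant under $\rho\mapsto-\rho$. So the same holds with $E^{cs}$ replaced by its image $E^{cu}$ under this map. The reverse of a vector of $E^u$ decays in forward time, so it lies in $E^{cs}$. Thus $E^u\subset E^{cu}$, and the annihilators of $E^{cs}$ and $E^{cu}$ meet only at $0$. For $\epsilon$ small, $\mathbf 1_K$ is therefore equal almost everywhere to a continuous function. This function is compactly supported, with values in $\{0,1\}$, on the connected noncompact manifold $S^*\M$. Hence it vanishes.

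Let $\nu\ge0$ be a smooth compactly supported density on a local strong unstable manifold. This manifold is smooth and transverse to $E^{cs}$, so $\langle\Pi'_\mu\sigma_t,\nu\rangle=O(\mu^{-\infty})$. Also $\langle\Pi_\mu\sigma_t,\nu\rangle=O(\mu^{-c})$. Each dyadic piece tends to $0$ as $t\to\infty$, since $\sigma_t\to0$ in $L^1$. By dominated convergence, $\nu(K)\le\lim\langle\sigma_t,\nu\rangle=0$.
\end{proof}

\section{Local energy decay}\label{decay}

We now assume that $G_*$ satisfies the conclusion of Proposition \ref{pthin}. We set $m_1=\lfloor L^{1/12}\rfloor$ and $m=m_1^2$.

\subsection{Escape after two new sites}

\begin{lemm}\label{escape}
The following holds if $\V$ is small. Suppose that the reference geodesic from $\rho$ hits $z$ and $z'$ as in Lemma \ref{kick}(ii) during $[s,s+1]$, where $s\le m$. Suppose also that it does not otherwise meet their bumps before time $s+T_0$. Then, with respect to the variables of $z$ and $z'$, the geodesic of $G_\omega$ from $\rho$ stays in $\U$ during $[0,t]$ with probability at most $h^{-o(1)}e^{-ct}$.
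\end{lemm}

\begin{proof}
Write $\omega$ for these variables, and iterate the map $(\rho,\omega)\mapsto(\Phi^1_\omega(\rho),\omega)$. It is $C^2$ close to $\Phi^1\times\mathrm{Id}$. The bundle $E^u$ consists of normal Jacobi fields. By Lemma \ref{kick}(ii), there is a space of parameters of dimension $\dim E^u$ whose unit vectors produce variations of size $\approx a$ in the unstable cone.

Until time $s+T_0$ these variations are only transported, and they reach size $\gtrsim e^{cT_0}a$. Later passages through the two sites add $O(a)$ per unit of time. Since $T_0$ is large, the variations stay in the cone and grow exponentially. So Lemma \ref{disc} applies to the discs $D\subset\{\rho\}\times\R^k$ parallel to this space, with $s_0=O(\log(1/a))=o(L)$.

Take $s_i=Cs_0+iT_1$. We claim that, for any $\eta>0$, the hypothesis of Lemma \ref{disc} holds if $T_1$ is large and $\V$ and $h$ are small. Otherwise there is a sequence of counterexamples with $T_1\to\infty$, $h\to0$ and metrics tending to $G_*$. The intrinsic balls have been tangent to the unstable cone for longer and longer times. A subsequence therefore converges in $C^1$ to a local strong unstable manifold of $G_*$. The points of $f_{s_i}(E)$ stay in $\U$ for time $T_1$ in both directions, so they accumulate on the trapped set. That set would then have positive measure in the limit ball, contrary to our assumption.

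We choose $\eta$ with $C\eta\le1/2$ and integrate over the parallel discs.
\end{proof}

\subsection{Words}

Let $\U_0\Subset\U_1\Subset\U$ be neighborhoods of the trapped sets. Put $d_m(\rho,\rho')=\max_{0\le t\le m}\mathrm{dist}(\Phi^t\rho,\Phi^t\rho')$, for the reference flow. Consider the points with $0.4\le|\xi|\le2.1$ whose reference orbit stays in $\overline\U_1$ during $[0,m]$. Choose among them a maximal family $(\rho_\alpha)$ which is $\delta$-separated for $d_m$. It has $h^{-o(1)}$ elements.

By smoothing its Voronoi cells we get functions $\chi_\alpha\ge0$ supported in $\{d_m(\cdot,\rho_\alpha)\le3\delta\}$ and bounded in every $S_\nu$, $\nu>0$. They satisfy $\sum\chi_\alpha\le1$, with equality near the points with $1/2\le|\xi|\le2$ which stay in $\U_0$ during $[0,m]$. Set $A_\alpha=\Op(\chi_\alpha)$ and $A=\sum A_\alpha$. By G\aa rding's inequality,
\begin{equation}\label{subprob}
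\sum_\alpha\|A_\alpha v\|^2\le(1+h^{1/2})\|v\|^2 .
\end{equation}

For a word $w=(w_1,\dots,w_k)$ with $km=O(L)$, let
\[
U_w=U(m)A_{w_k}\cdots U(m)A_{w_1}.
\]
We only keep the words in which $\Phi^m(\rho_{w_i})$ is within $C\delta$ of $\rho_{w_{i+1}}$ for all $i$. Each letter then has at most $e^{Cm}$ successors, there are $h^{-O(1)}$ words, and each word defines a path. Summing the discarded words according to their first forbidden transition, we get from Egorov's theorem
\[
(U(m)A)^k=\sum_wU_w+O(h^\infty).
\]
By Duhamel's formula, $U_w$ is independent, up to $O(h^\infty)$, of the variables of any site which its path does not touch.

The \emph{sample times} of a path are the multiples of $m_1$. A step, other than the first, is \emph{fresh} if one of its sample times is not recurrent. This depends only on that step and the earlier ones.

\begin{lemm}\label{count}
Fix a word and a path $x'$. The number of ways to add a letter, so that the new step is not fresh, is $e^{o(m)}$. So is the number of ways to add a letter all of whose sample points are near $x'$.
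\end{lemm}

\begin{proof}
For each sample time $s$ of the new step, record the sign and the integer part of the matching time $s'$. There are $(CL)^{m_1}=e^{o(m)}$ records.

Take two letters with the same record. They start $O(\delta)$ apart, so during the step their difference is a Jacobi field up to $O(\delta^2e^{Cm})$. Its tangential part is affine in time, hence $O(m\delta)$. Let $\nu(\cdot)$ be the phase space norm of its normal part, extended by $0$ before the step. The matching at $s$ persists on $[s,s+m_1]$ with tolerance $e^{Cm_1}\ell'$. In the second case this gives $\nu\le e^{Cm_1}\ell'$ directly. In the first case it gives
\[
\nu(s+u)\le(1+1/m)\,\nu(s'\pm u)+e^{Cm_1}\ell',\qquad0\le u\le m_1 .
\]
Since $s'\pm u\le s+u-T_0$, induction yields $\nu\lesssim me^{Cm_1}\ell'$.

The letters with a given record thus lie in a $d_m$-ball of radius $e^{Cm_1}\delta$. They are $\delta$-separated, and on an ordinary ball of radius $C\delta$ the distance $d_m$ agrees with a norm up to $o(\delta)$. Comparing volumes, there are at most $e^{Cm_1}$ of them.
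\end{proof}

\begin{lemm}\label{decoh}
For each fixed unit vector $v$,
\[
\E\|(U(m)A)^kv\|^2\le h^{-o(1)}\sum_w\E\|U_wv\|^2+O(h^\infty).
\]
\end{lemm}

\begin{proof}
Say that two words are linked if all the sample points of each are near the path of the other. By Lemma \ref{count}, a word is linked to $h^{-o(1)}$ words. It therefore suffices to show that $\E\langle U_wv,U_{w'}v\rangle=O(h^\infty)$ for unlinked words. By Lemma \ref{private}(i), after exchanging them if necessary, $w$ hits a site $z$ which $w'$ does not touch. We show that the average of $U_w$ in $\zeta=\omega_{j,z,0}$ is $O(h^\infty)$.

Put $y=hL^2/(a\ell)=h^{1-o(1)}$. By (\ref{formP}) and $\vartheta\ge0$, we have $\mathrm{Im}\,P\le Ch^2$ for $-y\le\mathrm{Im}\,\zeta\le0$. So $U_w$ is bounded and holomorphic in this strip. On the line $\mathrm{Im}\,\zeta=-y$, the damping in $P$ has order $h^{1-o(1)}$. There $U(m)A_\alpha$ is the undamped propagator composed with a pseudodifferential operator, and every term in the symbol of the latter contains the factor
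\[
\exp\Big(-\frac{L^2}{2\ell}\int_0^m\big(\vartheta((x-z)/\ell)\,|\xi|^2_{G_0}\big)\circ\Phi^t\,dt\Big).
\]
For the step which hits $z$, this factor is at most $e^{-cL^2}$. Hence $U_w=O(h^\infty)$ on that line. We conclude by Stokes' formula, using an almost analytic extension of the density of $\zeta$; the error is $O(y^\infty)$.
\end{proof}

\subsection{Decay along one word}

The next estimate is deterministic.

\begin{lemm}\label{tube}
There are $C_1,c>0$ such that $\|U_w\|\le h^c$ for every word of duration $km\approx C_1L$.
\end{lemm}

\begin{proof}
Choose $\epsilon_0\ll\epsilon_1\ll\theta$, and put $\varrho=h^{1/2-\epsilon_0}$. Split $w$ into a middle part of duration $t_1\approx\epsilon_1L$ and two long parts. Then $U_w=U_+U(t_1)BU_-+O(h^\infty)$, where $B$ has a bounded symbol in $S_{C\epsilon_1}$.

\emph{Localization.} Let $Y_+$ be the set of starting points of sequences $(\rho_i)$ such that $\mathrm{dist}(\rho_{i+1},\Phi^m\rho_i)\le\varrho$ and which follow the last part of $w$ within $4\delta$. Define $Y_-$ in the same way, backward in time, from the first part. We insert cutoffs step by step, starting from the two ends of the word and smoothing each one at scale $\varrho e^{-Cm}$. By Egorov's theorem,
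\[
U_+=U_+B_++O(h^\infty),\qquad U_-=B_-U_-+O(h^\infty),
\]
where $B_\pm$ have bounded symbols in $S_{(1-\epsilon_0)/2}$ supported in $Y_\pm$. It suffices to bound $B_+U(t_1)BB_-$.

\emph{Flatness.} We claim that, in any ball of radius $h^{1/2-C\epsilon_1}$, the set $Y_+$ lies within $O(\varrho)$ of an affine space whose direction $E_+$ is close to $E^{cs}$.

Fix one sequence starting in the ball, and let $D_i=d\Phi^m(\rho_i)$. Push $E^u$ forward from the first point, and pull $E^{cs}$ back from the last one. This gives a dominated splitting for $(D_i)$, whose slower space at $i=0$ we call $E_+$. The differences $v_i$ with another sequence satisfy $v_{i+1}=D_iv_i+O(\varrho)$ as long as $|v_i|\le h^{1/3}$.

Suppose that the unstable component of $v_0$ exceeds $C\varrho$. By domination, $v_i$ enters the unstable cone within time $O(\epsilon_1L)$, while its norm is still below $h^{1/3}$. From then on $v_{i+1}=D_iv_i+O(|v_i|)$, because $\varrho\lesssim|v_i|\lesssim\delta$. So $v_i$ stays in the cone and grows exponentially. If $C_1$ is large, this contradicts $|v_i|\lesssim\delta$, which proves the claim. In the same way $Y_-$ is flat, with a direction $E_-$ close to the symplectic orthogonal of $E^u$.

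\emph{Uncertainty.} Decompose $B=\sum B_\gamma$ according to balls of radius $h^{1/2-C\epsilon_1}$. For $C$ large, both $B_\gamma$ and $U(t_1)B_\gamma U(-t_1)$ have symbols in some $S_\nu$ with $\nu<1/2$, and their supports have bounded overlap. By the Cotlar--Stein lemma, it suffices to bound each $B_+U(t_1)B_\gamma B_-$. We may assume that the ball meets $Y_-$ and that its image meets $Y_+$.

Let $e$ be a unit vector symplectically orthogonal to $E_-$. It lies in the unstable cone. Let $X$ be the affine function with Hamiltonian vector field $e/\varrho$ which vanishes on the affine space approximating $Y_-$. Let $Y$ be an affine function which vanishes on the affine space approximating $Y_+$, with $|dY|=1/\varrho$ and $|dY(d\Phi^{t_1}e)|\gtrsim e^{ct_1}/\varrho$. By flatness, $\hat XB_\gamma B_-$ is bounded, and $B_+(\hat Y+i)$ is bounded microlocally on the image of the ball. Lemma \ref{unc} applies with $\sigma\gtrsim h^{2\epsilon_0}e^{ct_1}$. This is a negative power of $h$, since $\epsilon_0\ll\epsilon_1$.
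\end{proof}

\subsection{Proof of Proposition \ref{pdecay}}

We first show that, for some $k$ with $km=O(L)$,
\begin{equation}\label{open}
\|(U(m)A)^k\|\le h\qquad\text{with probability }1-O(h^2).
\end{equation}
Fix a unit vector $v$, and put $v_w=U(-m)U_wv$ and $k_1=\lfloor\theta L/m\rfloor$.

Let $w$ be a word whose last step is fresh, with last letter $\alpha$. Lemma \ref{private}(ii) provides two sites $z,z'$ which the earlier steps do not touch, and to which Lemma \ref{escape} applies for every $\rho$ with $d_m(\rho,\rho_\alpha)\le4\delta$. Up to $O(h^\infty)$, the vector $v_w$ does not depend on their variables, and it is microlocalized in this $d_m$-ball.

Now sum over the continuations $w'$ of length $k_1$. There are $h^{-C\theta}$ of them, so Egorov's theorem gives
\[
\sum_{w'}\|v_{ww'}\|^2=\langle\Op(b_\omega)v_w,v_w\rangle+O(h^{1/2})\|v_w\|^2+O(h^\infty).
\]
Here $b_\omega\in S_{1/10}$ is the product of a cutoff to the $d_m$-ball and of the functions $(\sum_\beta\chi_\beta^2)\circ\Phi^{im}$, $1\le i\le k_1$. It takes values in $[0,1]$, and it vanishes unless the orbit stays in $\U$ for time $k_1m$. By Lemma \ref{escape}, its average over the variables of $z$ and $z'$ is bounded by a positive power of $h$. Hence
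\begin{equation}\label{gain}
\sum_{w'}\E\|v_{ww'}\|^2\le h^c\,\E\|v_w\|^2+O(h^\infty).
\end{equation}

In each word, mark the first fresh step, then the first fresh step at least $k_1$ steps later, and so on. Let $\Sigma_i$ be the sum of $\E\|v_w\|^2$ over the words of length at most $k$ which end at their $i$-th mark. By (\ref{subprob}) and (\ref{gain}), $\Sigma_1\le2$ and $\Sigma_{i+1}\le2h^c\Sigma_i+O(h^\infty)$. By (\ref{subprob}) again, the words of length $k$ with more than $N$ marks contribute $O(h^{cN})$ to $\sum\E\|U_wv\|^2$.

In any other word, the fresh steps lie in $N$ intervals of $k_1$ steps. By Lemma \ref{count} there are at most $h^{-CN-o(1)}$ such words, where $C$ does not depend on the constant $km/L$. By Lemma \ref{tube}, each of them has $\|U_w\|\lesssim h^{c\lfloor km/C_1L\rfloor}$.

We choose $N$ large, and then $km/L$ large. Lemma \ref{decoh} gives $\E\|(U(m)A)^kv\|^2\le h^{n+5}$. Now $A=A\tilde A+O(h^\infty)$ for a fixed operator $\tilde A$ with Hilbert--Schmidt norm $O(h^{-n/2})$. Summing over an orthonormal basis, we get $\E\|(U(m)A)^k\|^2\lesssim h^5$, and (\ref{open}) follows. So almost surely (\ref{open}) holds for all large integers $1/h$.

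It remains to remove the cutoffs $A$. We use the Isozaki--Kitada parametrix of \cite[Theorem 5.1]{Bo}. Given $N$ and a small $\epsilon$, it provides a strongly outgoing area, which every escaping geodesic with $1/2\le|\xi|\le2$ eventually enters. If $\chi^+$ is supported there and $0\le t\le T/h$, then $U(t)\Op(\chi^+)$ is, up to $O(h^N)$, an operator whose kernel is supported in $r>1/\epsilon$. For $\epsilon$ small, this gives
\begin{equation}\label{out}
\chi U(t)\Op(\chi^+)=O(h^N),\qquad0\le t\le T/h .
\end{equation}
Let $B_0=\tilde\varphi(P)\chi$, with $\tilde\varphi=1$ near $\mathrm{supp}\,\varphi$. For $t\ge(k'+3)m$,
\[
U(t)B_0=U(t-k'm)(AU(m))^{k'}B_0+\sum_{i<k'}U(t-(i+1)m)(1-A)U(m)(AU(m))^iB_0 .
\]
With $k'=Nk$, the first term is $O(h^N)$ by (\ref{open}).

Each of the other terms contains $(1-A)U(m)B$, with $B=A$ or $B=B_0$. A geodesic which stays in a fixed large compact set during $[0,2m+C]$ lies in $\U_0$ during $[m,2m]$. At the energies of $\mathrm{supp}\,\varphi$, such geodesics therefore contribute $O(h^\infty)$. The others reach a fixed compact part of the strongly outgoing area at an integer time at most $3m$. We partition them according to this time and apply Egorov's theorem and (\ref{out}). After composition with $\chi\varphi(P)$, the sum is $O(Lh^N)$.

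This proves the proposition for $t>0$ and $1/h\in\mathbb N$, uniformly for $\varphi$ in bounded sets. The other values of $h$ follow by rescaling, and negative times by taking adjoints. \qed

\section{Strichartz estimates on logarithmic time intervals}\label{logtime}

In this section the metric is fixed. Because of conjugate points, there is no dispersion estimate for $|t|\gg1$. We replace it by an inverse inequality.

Define $Su=h^{n/4}\chi U(t)\varphi(P)u$ for $t\in[0,1]$, and use the measure $h^{-n/2}dG$ in the target. By \cite{BGT}, the kernel of $SS^*$ is $O(|t-s|^{-n/2})$, and $S$ is uniformly bounded from $L^2$ to $L^pL^q$ for all admissible pairs. Let $p_0=2(n+2)/n$.

Fix $\psi\in C_0^\infty(\R^n)$ equal to $1$ on the unit ball. An \emph{$H$-cell of scale $s$}, where $h\le s\le h^{1/2}$, is an operator given in a chart by
\[
\Psi=\psi\Big(\frac{x-x_0}{Hs}\Big)\,\psi\Big(\frac{s(hD-\xi_0)}{Hh}\Big),\qquad|\xi_0|\lesssim1 .
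\]

\begin{lemm}\label{inverse}
Let $\|u\|\le1$ and $\|Su\|_{L^{p_0}}\ge\eta$, where $h^\theta\le\eta\le1/2$. There are $t\in[0,1]$, $H\le\eta^{-C}$ and an $H$-cell $\Psi$ such that $\|\Psi U(t)u\|\ge1/H$.
\end{lemm}

\noindent{\it Proof.} See Appendix \ref{app}.

\begin{lemm}\label{corr}
Let $\Psi$ and $\Psi'$ be $H$-cells over a fixed compact set. If $\theta'$ is small, $H\le h^{-\theta'}$ and $1\le t\le\theta'L$, then
\[
\|\Psi'U(t)\tilde\varphi(P)\Psi^*\|\lesssim H^Ce^{-ct}.
\]
\end{lemm}

\begin{proof}
Let $s,s'$ be the scales and $(x_0,\xi_0)$, $(x_0',\xi_0')$ the centers. Write $\Phi^t=(x^t,\xi^t)$. By homogeneity, $\xi\cdot\partial_\xi x^t=t\dot x^t$. Let $C_2$ be a large constant.

\emph{First case: $ss'\ge he^{-C_2t}$.} Both cells are microlocalized in balls of radius $h^{1/2-\theta}$. We may assume that the flow connects these balls, since otherwise the operator is $O(h^\infty)$. The orbit of $(x_0,\xi_0)$ then lies in $\U$ except for bounded times at both ends, so $\|d\Phi^t\|\gtrsim e^{ct}$.

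Let $X$ range over the components of $(x-x_0)/s$ and $s(\xi-\xi_0)/h$, and let $Y$ range over the analogous functions for $\Psi'$. Up to sign, the numbers $h\{X,Y\circ\Phi^t\}$ are the entries of $d\Phi^t$ multiplied by $h/ss'$, $s/s'$, $s'/s$ or $ss'/h$. All these factors are at least $ss'/h$. The first one multiplies $\partial_\xi x^t$, whose norm is $\gtrsim1$. So for some choice of $X$ and $Y$,
\[
\sigma\gtrsim\max\Big(\frac h{ss'},\frac{ss'}he^{ct}\Big)\ge e^{ct/2}.
\]
The operators $\hat X\tilde\varphi(P)\Psi^*$ and $\Psi'(\hat Y+i)$ are $O(H)$, and Lemma \ref{unc} gives the result.

\emph{Second case: $ss'\le he^{-C_2t}$.} Use a partition of unity of phase space into $e^{Ct}$ pieces of size $e^{-C't}$. Consider a piece $b$ centered at $(x_1,\xi_1)$, and let $(y_1,\eta_1)=\Phi^t(x_1,\xi_1)$. Put $X=\xi_1\cdot(x-x_0)$ and $Y=\eta_1\cdot(x-x'_0)$. Then $|\{X,Y\circ\Phi^t\}|=t|\eta_1|_G^2$ at the center. If $C'$ is large, this bracket is $\gtrsim1$ on the whole piece.

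Let $v=U(t)\Op(b)\Psi^*f$ with $\|f\|=1$. Egorov's theorem gives $\|\Op(X\circ\Phi^{-t})v\|\lesssim Hs+he^{Ct}$. On the microsupport of $v$, the level sets of $Y$ are noncharacteristic for this operator. We factor it as an evolution operator in the variable $Y$, as in \cite{KTZ}. The energy inequality bounds the squared $L^2$ norm of $v$ on each level set by $e^{Ct}Hs/h$. Hence
\[
\|\Psi'v\|^2\lesssim\|\langle Y/Hs'\rangle^{-1}v\|^2\lesssim e^{Ct}H^2ss'/h .
\]
The constants $C$ do not depend on $C_2$. We sum over the pieces and take $C_2$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plog}]
Let $\beta_k$ be the norm of $SU(k)S^*$ from $L^{p_0'}$ to $L^{p_0}$, for $2\le k\le\theta'L/2$. We claim that $\beta_k\lesssim e^{-ck}$. This is clear if $\beta_k$ is below a small fixed power of $h$.

Otherwise, apply Lemma \ref{inverse} to a multiple of $\tilde\varphi(P)U(k)S^*f$, where $f$ nearly attains the norm. We get a cell $\Psi'$ with $\|\Psi'U(k+t')\tilde\varphi(P)S^*\|\gtrsim\beta_k^C$. Take the adjoint and apply Lemma \ref{inverse} again. We get a cell $\Psi$ and a time $t\in[k-1,k+1]$ such that
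\[
\|\Psi'U(t)\tilde\varphi(P)\Psi^*\|\gtrsim\beta_k^{C},\qquad H\lesssim\beta_k^{-C}.
\]
Lemma \ref{corr} proves the claim.

We interpolate with the uniform bounds for the other admissible pairs. For $2<p<\infty$, the norm of $SU(k)S^*$ from $L^{p'}L^{q'}$ to $L^pL^q$ is then $O(e^{-c|k|})$. These operators are the blocks of the $TT^*$ operator on $[0,\theta'L/2]$, and Young's inequality concludes the proof. The case $p=\infty$ is trivial.
\end{proof}

\appendix

\section{Proof of Lemma \ref{inverse}}\label{app}

Inverse inequalities of this kind are known on $\R^n$ \cite{BV} and for some variable coefficient operators \cite{Ja}. We derive the one we need from Lee's bilinear theorem, which is also used in \cite{HSTZ}, and from a variant of the decomposition of \cite{BG}.

Lee's theorem \cite{Le} contains the following statement. Let $T_\Lambda f=\int e^{i\Lambda\phi(t,x,\xi)}b(t,x,\xi)f(\xi)\,d\xi$, where $b$ is smooth with compact support and $\phi$ is $C^\infty$ close to $x\cdot\xi-t|\xi|^2/2$. If the supports of $f$ and $g$ are at distance $\approx1$, then
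\begin{equation}\label{lee}
\|T_\Lambda f\,T_\Lambda g\|_{L^\gamma(\R^{1+n})}\lesssim_\epsilon\Lambda^{\epsilon-(n+1)/\gamma}\|f\|_2\|g\|_2,\qquad\gamma=\frac{n+3}{n+1}.
\end{equation}

\emph{Step 1: a level set and a time interval.} For a space-time set $\cE$, write $\alpha=|\cE|^{2/(n+2)}$. Let $|f|\le|\cE|^{-1/p_0'}\mathbf 1_\cE$, and let $f'$ be similarly adapted to a set $\cE'$ with $\alpha'\le\alpha$. The part of $\langle SS^*f,f'\rangle$ where $|t-s|\approx2^i$ is bounded by a constant times
\[
\min\Big((2^i/\alpha)^{1/2},\ (\sqrt{\alpha\alpha'}/2^i)^{n/2}\Big).
\]
The first bound uses the $L^2$ norm of $f$ and the Strichartz estimate for $f'$. The second uses the kernel estimate. The sum over $i$ is $O((\alpha'/\alpha)^c)$. As in \cite{BS}, it follows that $S$ maps $L^2$ to the Lorentz space $L^{p_0,2}$. Consequently $\|Su\|_{L^{p_0,\infty}}\ge\eta^C$, and there is a set $\cE$ on which $|Su|\ge\eta^C\alpha^{-n/4}$.

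Let $f=\mathbf 1_\cE Su/|Su|$, so that $\|S^*f\|\ge\eta^C|\cE|^{1/p_0'}$. Cut time into intervals $J$ of length $\alpha$. For any $H_0\ge1$, the Strichartz and kernel estimates give
\[
\|S^*f\|^2\lesssim H_0\sum_J|\cE\cap(J\times\M)|^{2/p_0'}+H_0^{-n/2}|\cE|^{2/p_0'} .
\]
Since $2/p_0'>1$, one interval carries a proportion $\eta^C$ of $\cE$. The trivial $L^2$ and $L^\infty$ bounds for $S$ show that $\eta^Ch\le\alpha\le\eta^{-C}$.

We now change $\alpha$ by a factor $\eta^{\pm C}$, shrink $\cE$, and replace $u$ by some $U(t)u$. For a small constant $\alpha_0$, we obtain
\begin{equation}\label{level}
h\le\alpha\le\alpha_0,\qquad\cE\subset[0,\alpha]\times\M,\qquad|\cE|\le\alpha^{1+n/2},\qquad\int_\cE|Su|^2\ge\eta^C\alpha .
\end{equation}
By the WKB parametrix of \cite{BGT}, we may work in one chart and assume that
\[
Su=h^{-n/4}\int e^{i\phi(t,x,\xi)/h}b(t,x,\xi)\hat u(\xi)\,d\xi,\qquad\phi=x\cdot\xi-t|\xi|_{G(x)}^2/2+O(t^2),
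\]
where $\hat u$ is the unitary semiclassical Fourier transform.

\emph{Step 2: separated frequencies.} Define $u_Q$ by $\hat u_Q=\mathbf 1_Q\hat u$. Let $Q$ and $Q'$ be cubes of side $\varrho$ at distance $\approx\varrho$, and put $\Lambda=\alpha\varrho^2/h\ge1$. We claim that
\begin{equation}\label{bil}
\int_\cE|Su_Q\,Su_{Q'}|\lesssim\alpha\Lambda^{-c}\|u_Q\|\,\|u_{Q'}\| .
\end{equation}
Let $\xi_0\in Q$. Cover $[0,\alpha]\times\R^n$ by tubes of radius $\alpha\varrho$ about the geodesics $x(t)$ issued from points $(y,\xi_0)$. By nonstationary phase, on one tube $Su_Q$ depends only on the part of $u_Q$ within $O(\alpha\varrho)$ of $y$, up to tails which decrease rapidly in $\Lambda$ and in the distance. By Cauchy--Schwarz, it suffices to treat one tube.

Set $t=\alpha t'$, $x=x(t)+\alpha\varrho x'$ and $\xi=\xi_0+\varrho\xi'$. Since $\partial_\xi\phi(t,x(t),\xi_0)=y$, Taylor's formula gives, in $C^\infty$,
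\[
h^{-1}\big(\phi(t,x,\xi)-\phi(t,x,\xi_0)-\varrho\,y\cdot\xi'\big)=\Lambda\big(x'\cdot\xi'-t'|\xi'|^2_{G(y)}/2+O(\alpha)\big).
\]
In the new variables $\cE$ has measure $\lesssim\Lambda^{-n/2}$. By H\"older's inequality and (\ref{lee}), the integral over the tube is at most a constant times
\[
\alpha\Lambda^n\,\Lambda^{\epsilon-(n+1)/\gamma}\,\Lambda^{-\frac n2(1-1/\gamma)}=\alpha\Lambda^{\epsilon-1/(n+3)}
\]
times the product of the norms. This proves (\ref{bil}).

\emph{Step 3: a frequency block.} Let $\varrho_i=2^i(H_1h/\alpha)^{1/2}$, $i\ge0$, and use nested grids of cubes with these sides. A block of level $i$ is a union of cubes of side $\varrho_i$ which all touch one of them.

Fix $(t,x)$ and a block $\mathcal Q$ of level $i+1$. Let $Q$ be the cube of level $i$ in $\mathcal Q$ with the largest $|Su_Q(t,x)|$. Let $\mathcal Q'\subset\mathcal Q$ be the block of the cubes which touch $Q$. Then either
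\[
|Su_{\mathcal Q'}|\ge(1-(i+2)^{-2})|Su_{\mathcal Q}|,
\]
or $|Su_{\mathcal Q}|^2\lesssim(i+2)^2|Su_Q\,Su_{Q'}|$ for a cube $Q'\subset\mathcal Q$ which does not touch $Q$. We iterate this from the top level, integrate over $\cE$, and use (\ref{bil}) and Cauchy--Schwarz. We find
\[
\int_\cE|Su|^2\lesssim|\cE|\max_{\mathcal Q\text{ of level }0}\|Su_{\mathcal Q}\|_\infty^2+\alpha\sum_{i\ge0}(i+2)^2(4^iH_1)^{-c}.
\]
Choose $H_1=\eta^{-C}$ with $C$ large. By (\ref{level}), $|Su_{\mathcal Q}(t,x)|\ge\eta^C\alpha^{-n/4}$ for some block $\mathcal Q$ of level $0$ and some $(t,x)$ with $t\le\alpha$.

This means that $|\langle u,g\rangle|\ge\eta^C$, where $g$ is the unit vector with $\hat g$ proportional to $\mathbf 1_{\mathcal Q}e^{-i\phi(t,x,\cdot)/h}\bar b$. Let $s=(h\alpha)^{1/2}$. The block has diameter $O(H_1^{1/2}h/s)$, and $\partial_\xi\phi$ varies by $O(H_1^{1/2}s)$ on it. Let $\xi_0$ be a point of the block and $x_0=\partial_\xi\phi(t,x,\xi_0)$. Since $\mathbf 1_{\mathcal Q}$ has a quarter of a derivative in $L^2$, the norm of $g$ outside $|x-x_0|\le Hs$ is $O(\eta^{-C}H^{-1/4})$. Take for $H$ a large power of $1/\eta$. Then $\|g-\Psi^*g\|\le|\langle u,g\rangle|/2$, and hence $\|\Psi u\|\ge1/H$. \qed

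\begin{thebibliography}{99}

\bibitem{BS} {\sc J.-G. Bak, A. Seeger}, {\it Extensions of the Stein--Tomas theorem}, Math. Res. Lett. 18 (2011).

\bibitem{BT} {\sc V. Baladi, M. Tsujii}, {\it Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier 57 (2007).

\bibitem{BV} {\sc P. B\'egout, A. Vargas}, {\it Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{Bo} {\sc J.-M. Bouclet}, {\it Strichartz estimates on asymptotically hyperbolic manifolds}, Anal. PDE 4 (2011). Numbers refer to the arXiv version of November 2007.

\bibitem{BD} {\sc J. Bourgain, S. Dyatlov}, {\it Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).

\bibitem{BG} {\sc J. Bourgain, L. Guth}, {\it Bounds on oscillatory integral operators based on multilinear estimates}, GAFA 21 (2011).

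\bibitem{BGT} {\sc N. Burq, P. G\'erard, N. Tzvetkov}, {\it Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).

\bibitem{BGH} {\sc N. Burq, C. Guillarmou, A. Hassell}, {\it Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics}, GAFA 20 (2010).

\bibitem{CR} {\sc M. Combescure, D. Robert}, {\it Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow}, Asymptot. Anal. 14 (1997).

\bibitem{Do} {\sc D. Dolgopyat}, {\it Limit theorems for partially hyperbolic systems}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem{Dy} {\sc S. Dyatlov}, {\it Spectral gaps for normally hyperbolic trapping}, Ann. Inst. Fourier 66 (2016).

\bibitem{DG} {\sc S. Dyatlov, C. Guillarmou}, {\it Microlocal limits of plane waves and Eisenstein functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

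\bibitem{ER} {\sc S. Eswarathasan, G. Rivi\`ere}, {\it Perturbation of the semiclassical Schr\"odinger equation on negatively curved surfaces}, arXiv:1405.3231.

\bibitem{HPS} {\sc M. Hirsch, C. Pugh, M. Shub}, {\it Invariant manifolds}, Lecture Notes in Math. 583, Springer (1977).

\bibitem{HSTZ} {\sc X. Huang, C. D. Sogge, Z. Tao, Z. Zhang}, {\it Lossless Strichartz and spectral projection estimates on unbounded manifolds}, arXiv:2504.07238.

\bibitem{HSY} {\sc B. Hunt, T. Sauer, J. Yorke}, {\it Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{IV} {\sc M. Ingremeau, M. Vogel}, {\it Emergence of Gaussian fields in noisy quantum chaotic dynamics}, arXiv:2306.11617; {\it Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature}, arXiv:2403.13739.

\bibitem{Ja} {\sc C. Jao}, {\it Refined mass-critical Strichartz estimates for Schr\"odinger operators}, arXiv:1708.04697.

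\bibitem{KTZ} {\sc H. Koch, D. Tataru, M. Zworski}, {\it Semiclassical $L^p$ estimates}, Ann. Henri Poincar\'e 8 (2007).

\bibitem{Le} {\sc S. Lee}, {\it Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces}, J. Funct. Anal. 241 (2006).

\bibitem{NZ1} {\sc S. Nonnenmacher, M. Zworski}, {\it Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009).

\bibitem{NZ2} {\sc S. Nonnenmacher, M. Zworski}, {\it Decay of correlations for normally hyperbolic trapping}, Invent. Math. 200 (2015).

\bibitem{SX} {\sc R. Saghin, Z. Xia}, {\it Partial hyperbolicity or dense elliptic periodic points for $C^1$-generic symplectic diffeomorphisms}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{Ta} {\sc Z. Tao}, {\it Spectral gap for surfaces of infinite volume with negative curvature}, preprint (2024).

\bibitem{Ts} {\sc M. Tsujii}, {\it Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).

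\bibitem{Va} {\sc L. Vacossin}, {\it Spectral gap for obstacle scattering in dimension 2}, Anal. PDE 17 (2024).

\bibitem{JW} {\sc J. Wang}, {\it Strichartz estimates for convex co-compact hyperbolic surfaces}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem{WW} {\sc W. Wang}, {\it Resolvent estimate for asymptotically hyperbolic surfaces without evenness assumption}, arXiv:2609.14914.

\bibitem{WZ} {\sc J. Wunsch, M. Zworski}, {\it Resolvent estimates for normally hyperbolic trapped sets}, Ann. Henri Poincar\'e 12 (2011).

\bibitem{Er1} {\it Generic ergodicity of volume-preserving $C^1$ diffeomorphisms}, arXiv:2612.44215.

\bibitem{Er2} {\it A $C^1$-generic dichotomy: zero Lyapunov exponents or stable ergodicity}, arXiv:2612.45457.

\end{thebibliography}
\end{document}
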